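\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage{hyperref}
\usepackage{fullpage}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bU}{\mathbb{U}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
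\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Cor}{Corr}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\cspan}{\overline{span}}
\setlist[enumerate]{leftmargin=*,label=(\arabic*)}

\begin{document}
\title{All compact quantum groups give quantum symmetries of the Jiang--Su algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the representation category of any compact quantum group with countably many irreducible representations acts outerly on the Jiang--Su algebra $\cZ$, and hence on all classifiable C*-algebras. Neither the Kac property nor any approximation property is assumed. It follows that each real number $d\geq4$ is the index of an irreducible inclusion $\cZ\subset\bM_2(\cZ)$ whose standard invariant is Temperley--Lieb--Jones. We also construct trace-preserving outer actions on $\cZ$ of all countable residually finite dimensional discrete quantum groups, as expected by Kitamura, and of all countable amenable discrete quantum groups of Kac type.
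\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Since the work of Jones \cite{Jones} and Popa \cite{Popa}, finite index inclusions of operator algebras have been studied through the unitary tensor categories that they generate. An \emph{action} of such a category $\cC$ on a C*-algebra $A$ is a unitary tensor functor from $\cC$ to the category $\Cor(A)$ of non-degenerate $(A,A)$-correspondences. It is \emph{outer} if the functor is fully faithful. We are interested in the existence of outer actions on \emph{classifiable} C*-algebras, by which we mean separable simple nuclear C*-algebras that satisfy the UCT and absorb the Jiang--Su algebra $\cZ$ \cite{JS}. The decisive case is $\cZ$ itself, since an outer action on $\cZ$ induces one on every classifiable C*-algebra.

On Kirchberg algebras, the Toeplitz--Pimsner construction supplies outer actions of arbitrary countable categories \cite{Kit1,GKN}. In the stably finite case, there are inductive limit actions of fusion categories on AF-algebras \cite{CHJ} and on non-commutative tori \cite{EJ}. Not every category acts on $\cZ$: Evington--Gir\'on Pacheco \cite{EGP} ruled out the pointed categories with non-trivial $3$-cocycle. In the positive direction, Kitamura \cite[Theorems 1.1 and 4.5]{Kit2} recently proved that the representation category $\Rep G$ of a compact quantum group $G$ acts outerly on $\cZ$ when the dual of $G$ has an inner faithful finite dimensional unitary representation. This hypothesis forces the dual to be residually finite dimensional (RFD) and $G$ to be of Kac type, so that all intrinsic dimensions in $\Rep G$ are integers. We show that only countability is needed.

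\begin{thm}[Theorem \ref{thm_main}]\label{main_A}
Let $G$ be any compact quantum group with countably many equivalence classes of irreducible representations. Then $\Rep G$ admits an outer action on $\cZ$, and on every classifiable C*-algebra.
\end{thm}

By Woronowicz's Tannaka--Krein duality, the theorem applies to every countable unitary tensor category with a unitary fiber functor. Among the new cases are the $q$-deformations of compact semisimple Lie groups and the free orthogonal and free unitary quantum groups with arbitrary parameters. For $\SU_q(2)$, the results of \cite{Kit2} require $q+q^{-1}\in2\bZ_{\geq1}\cup-\bZ_{\geq2}$, whereas Theorem \ref{main_A} covers every $q\in[-1,1]\setminus\{0\}$.

A $\Rep G$-action should be thought of as a cocycle action of the dual discrete quantum group $\Gamma$. Under his hypothesis, Kitamura obtained a genuine $\Gamma$-action on $\cZ$ that stays outer on the hyperfinite $\mathrm{II}_1$ factor $\cR\supset\cZ$. After \cite[Theorem 5.1]{Kit2}, he left open whether this holds for all countable RFD discrete quantum groups. A variant of our construction settles this as well.

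\begin{thm}[Theorem \ref{thm_genuine}, Corollary \ref{cor_index}]\label{main_B}
The following hold.
\begin{enumerate}
\item Let $\Gamma$ be a countable discrete quantum group that is RFD, or amenable and of Kac type. Then $\Gamma$ has a trace-preserving outer action on $\cZ$ whose normal extension to $\cR$ is outer.
\item For every real number $d\geq4$, there is an irreducible unital inclusion $\cZ\subset\bM_2(\cZ)$ of Watatani index $d$ whose standard invariant is Temperley--Lieb--Jones.
\end{enumerate}
\end{thm}

The conclusion of (1) forces the Kac property by Vaes \cite[Theorem 3.5]{Vaes}, and we do not know whether the Kac property suffices. Likewise, the actions in Theorem \ref{main_A} cannot in general stay outer on $\cR$ (Remark \ref{rem_weak}). In particular, (2) is a C*-algebraic phenomenon and does not address Jones' problem on indices of irreducible hyperfinite subfactors. Categories without a fiber functor are not treated here.

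We now describe the proof and the plan of the paper. In Section \ref{sec_prelim}, we reduce Theorem \ref{main_A} to finding a free $G$-action whose fixed point algebra is simple, nuclear, monotracial, $KK$-equivalent to $\bC$, and has trivial relative commutant. In Section \ref{sec_infinite}, we consider the operation of adjoining an invariant isometry. It makes given elements full and destroys the relative commutant without changing the $KK$-class, but it also destroys all traces. In Section \ref{sec_main}, we restore a trace by passing to an extension by a mapping cone built from the Razak--Jacelon algebra $\cW$. This is possible because $\cW$ has a bounded trace and a purely infinite corona algebra. The main point is that, thanks to the cone, the preceding algebra lifts approximately to the extension. Alternating the two operations gives the desired action in the limit. Theorem \ref{main_B} is proved in Section \ref{sec_app}.

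\section{Preliminaries}\label{sec_prelim}

We use the following conventions.
\begin{itemize}[leftmargin=1.5em]
\item Tensor products of C*-algebras are minimal, $\cM(A)$ is the multiplier algebra of $A$, and $\cK:=\cK(\ell^2)$. We abbreviate ``unital completely positive'' to u.c.p. We fix a free ultrafilter $\cU$ on $\bZ_{\geq1}$.
\item For a linear map $\beta$ between C*-algebras, put $D_\beta(x,y):=\beta(x)\beta(y)-\beta(xy)$. We call $\beta$ \emph{$(F,\eps)$-multiplicative} if $\|D_\beta(x,y)\|\leq\eps$ for all $x,y\in F$.
\item A unital separable C*-algebra $A$ is called \emph{acyclic} if it is nuclear and the inclusion $\bC\to A$ is a $KK$-equivalence.
\end{itemize}
For the UCT and its permanence properties, see \cite{RS}.

\subsection{Input from classification theory}

The Razak--Jacelon algebra $\cW$ \cite{Jac} is separable, simple, nuclear, stably projectionless, and $KK$-equivalent to $0$. It is \emph{monotracial}: it has a unique tracial state $\tau_\cW$ and no unbounded traces. Throughout the paper,
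\[
\cM:=\cM(\cW),\qquad \cQ:=\cM/\cW,
\]
and $\pi\colon\cM\to\cQ$ is the quotient map. The trace $\tau_\cW$ extends to a faithful tracial state on $\cM$.

\begin{thm}\label{thm_input}
The following are known.
\begin{enumerate}
\item\label{in_corona} \textup{(\cite{Lin}, see also \cite{LN})} The C*-algebra $\cQ$ is purely infinite and simple.
\item\label{in_W} \textup{(\cite{EGLN,CE}, see also \cite{Naw})} If $D$ is separable, simple, nuclear, and monotracial, then $D\otimes\cW\cong\cW$.
\item\label{in_K} \textup{(Kirchberg, see \cite[Theorems A and B]{Gabe})} Let $C\cong C\otimes\cO_\infty$ be unital, separable, and nuclear, and let $D$ be unital, purely infinite, and simple. Each element of $KK(C,D)$ sending $[1]$ to $[1]$ is induced by a unital embedding $C\to D$. Two unital embeddings with the same $KK$-class are approximately unitarily equivalent.
\item\label{in_Z} \textup{(Classification, see \cite[Theorem A]{CGSTW})} If $A$ is acyclic and simple and has a unique tracial state, then $A\otimes\cZ\cong\cZ$.
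\item\label{in_D} \textup{(\cite[Theorem 1.1]{Dad})} A separable nuclear C*-algebra satisfies the UCT if each of its finite subsets can be approximated arbitrarily well inside C*-subalgebras satisfying the UCT.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem_excise}
Let $\omega$ be a state on $\cM$ and $S\subset\cM$ be a separable subset. There are positive norm one elements $a_m\in\cW$ such that $\|a_m(x-\omega(x))a_m\|\to0$ for all $x\in S$.
\end{lem}

\begin{proof}
An irreducible representation of $\cW$ extends to a faithful irreducible representation of $\cM$ whose image contains no non-zero compact operator. By Glimm's lemma, $\omega$ is a weak$^*$ limit of pure states. By the excision of pure states \cite{AAP}, for a finite set $F\subset S$ and $\eps>0$ there is a positive norm one element $c\in\cM$ with $\|c(x-\omega(x))c\|<\eps$ for $x\in F$. The same estimate holds for $cec/\|cec\|\in\cW$, if $e$ is taken far enough along an approximate unit of $\cW$.
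\end{proof}

\begin{lem}\label{lem_local}
Let $C\cong C\otimes\cO_\infty$ be acyclic, $Z\subset C$ be finite, and $\eps>0$. There are a finite set $F\subset C$ and $\eta>0$ with the following property. If $D$ is unital, purely infinite, and simple, and $j\colon C\to D$ is an isometric $(F,\eta)$-multiplicative u.c.p.\ map, then $j(Z)$ lies within $\eps$ of a unital copy of $\cO_\infty$ in $D$.
\end{lem}

\begin{proof}
Otherwise there is an asymptotically multiplicative sequence of counterexamples $j_m\colon C\to D_m$. It defines a unital embedding $j$ of $C$ into the ultraproduct $\prod_\cU D_m$, which is purely infinite and simple. Choose a unital embedding $C\to\cO_\infty$ by Theorem \ref{thm_input}\ref{in_K}, and unital embeddings $\cO_\infty\to D_m$. They give a second unital embedding $j'\colon C\to\prod_\cU D_m$. Since $C$ is acyclic, $j$ and $j'$ have the same $KK$-class and are thus approximately unitarily equivalent. Lifting a unitary from the ultraproduct gives a contradiction.
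\end{proof}

\subsection{Free actions of compact quantum groups}

From now on, $G$ is a compact quantum group such that the set $\Irr G$ of classes of irreducible representations is countable. Our reference is \cite{NT}. We write $\cO(G)$ for the Hopf $*$-algebra of $G$ and $C^u(G)$ for its universal C*-completion, with comultiplication $\Delta$, counit $\epsilon_G$, and Haar state $h$. An object of $\Rep G$ is a unitary matrix $U=(u_{ij})\in\bM_{n_U}(\cO(G))$ with $\Delta(u_{ij})=\sum_ku_{ik}\otimes u_{kj}$. The entries of $U\otimes U'$ are $u_{ij}u'_{kl}$.

\begin{df}
A \emph{$G$-algebra} is a separable C*-algebra $P$ with a $*$-homomorphism $\delta\colon P\to C^u(G)\otimes P$ such that $(\Delta\otimes\id)\delta=(\id\otimes\delta)\delta$, $(\epsilon_G\otimes\id)\delta=\id$, and the $*$-subalgebra of those $x$ for which $\delta(x)$ lies in the algebraic tensor product $\cO(G)\odot P$ is dense.
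\end{df}

Applying $\delta$ entrywise, and regarding $C^u(G)$ and $P$ as the two tensor factors, we put
\[
P_U:=\{a\in P^{n_U}\mid\delta(a)=Ua\},\qquad
\End_U(P):=\{z\in\bM_{n_U}(P)\mid\delta(z)=UzU^*\}.
\]
Here the elements of $P^{n_U}$ are column vectors. The entries of the elements of the spaces $P_U$ span the dense subalgebra in the definition. For the trivial representation, both spaces equal the fixed point algebra $P^G$, and $E:=(h\otimes\id)\delta$ is a conditional expectation onto it. We do not require $E$ to be faithful. More generally,
\[
a\mapsto(h\otimes\id)(U^*\delta(a))\qquad\text{and}\qquad z\mapsto(h\otimes\id)(U^*\delta(z)U)
\]
are contractive projections onto $P_U$ and $\End_U(P)$ that commute with equivariant completely positive maps. Hence these spaces are compatible with equivariant quotients and inductive limits. Since $a^*a\in P^G$ for $a\in P_U$, an approximate unit of $P^G$ is an approximate unit of $P$. A state $\varphi$ on $P$ is \emph{invariant} if $(\id\otimes\varphi)\delta=\varphi(\cdot)1$. For example, $\psi E$ is invariant for each state $\psi$ on $P^G$.

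The space $\cspan P_UP_U^*$ is an ideal of $\End_U(P)$. We say that $P$ is \emph{free} if this ideal is all of $\End_U(P)$ for every $U$, or equivalently, if it contains an approximate unit of $\bM_{n_U}(P)$. It suffices to check this for irreducible $U$. For a separable C*-algebra $I$, the $G$-algebra $(C^u(G)\otimes I,\Delta\otimes\id)$ is free, because $(C^u(G)\otimes I)_U=UI^{n_U}$.

\begin{rem}\label{rem_free}
Freeness passes to inductive limits and to the target of a non-degenerate equivariant $*$-homomorphism. It passes to extensions, since $P\mapsto P_U$ and $P\mapsto\End_U(P)$ preserve short exact sequences. It also passes to $pPp$ for a full projection $p$ of $P^G$, since then $\cspan P_UP_U^*=\cspan P_UpP_U^*$.
\end{rem}

The passage from free actions to tensor functors is well known (cf.\ \cite{DCY}).

\begin{lem}\label{lem_functor}
Let $P$ be a unital free $G$-algebra such that $A:=P^G$ satisfies $A'\cap P=\bC$. Let $D$ be a C*-algebra with $D'\cap\cM(D)=\bC$. Then $U\mapsto P_U\otimes D$ is an outer $\Rep G$-action on $A\otimes D$.
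\end{lem}

\begin{proof}
The space $P_U$ is an $(A,A)$-correspondence with inner product $a^*b$, and intertwiners act by matrix multiplication. The maps $P_U\otimes_AP_{U'}\to P_{U\otimes U'}$, $a\otimes b\mapsto(a_ib_k)_{i,k}$, are natural, associative, and isometric. By freeness, we can write $1=\sum_ma^m(b^m)^*$ with finitely many $a^m,b^m\in P_U$. For $c\in P_{U\otimes U'}$, the vectors $c^m:=(\sum_i(b^m_i)^*c_{ik})_k$ lie in $P_{U'}$, and $\sum_ma^m\otimes c^m$ is mapped to $c$. Thus $U\mapsto P_U$ and $U\mapsto P_U\otimes D$ are unitary tensor functors.

By Frobenius reciprocity and semisimplicity, it remains to show that a morphism $T\colon A\otimes D\to P_U\otimes D$ with $U$ irreducible is zero if $U$ is non-trivial and scalar if $U$ is trivial. For $d\in D$, slice $T(1\otimes d)$ by a functional on $D$. The result is an element of $P_U$ with entries in $A'\cap P=\bC$, that is, an invariant vector of $U$. If $U$ is non-trivial, this gives $T=0$. If $U$ is trivial, then $T(1\otimes D)\subset1\otimes D$, so $T$ is a central multiplier of $D$.
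\end{proof}

\section{Properly infinite models}\label{sec_infinite}

\subsection{Toeplitz algebras}

Let $Y$ be a countably generated correspondence over a separable C*-algebra $B$, and let $\cT_Y$ be its Toeplitz--Pimsner algebra. We use two facts.
\begin{enumerate}[label=(T\arabic*)]
\item\label{T_KK} The inclusion $B\subset\cT_Y$ is a $KK$-equivalence, and $\cT_Y$ is nuclear if $B$ is (\cite[Theorem 4.4]{Pim}, \cite[Theorem 7.2 and Section 8]{Kat}).
\item\label{T_FR} A representation of $\cT_Y$ on a Hilbert space $\cG$ is faithful if $B$ acts faithfully on $(Y\cG)^\perp$ (\cite[Theorem 2.1]{FR}).
\end{enumerate}

The following is an equivariant form of Kumjian's construction \cite{Kum}. Related constructions appear in \cite{Ueda,OS,Kit1}. Let $P$ be a $G$-algebra with an invariant state $\varphi$. Let $P^\sim$ be $P$ if $P$ is unital and its unitization otherwise. Consider the universal unital C*-algebra generated by a unital copy of $P^\sim$ and an isometry $s$ with
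\begin{equation}\label{eq_toeplitz}
s^*xs=\varphi(x)1\qquad(x\in P).
\end{equation}
It is the Toeplitz--Pimsner algebra of $L^2(P,\varphi)\otimes P^\sim$. We write $\cT(P,\varphi)$ for its C*-subalgebra generated by $P$ and $X:=\cspan PsP$, which is the whole algebra if $P$ is unital. By the invariance of $\varphi$, the formula $\delta(s):=1\otimes s$ extends $\delta$ and makes $\cT(P,\varphi)$ a $G$-algebra.

\begin{lem}\label{lem_toeplitz}
Suppose that $P$ is free. Put $\cT:=\cT(P,\varphi)$ and $Y:=X\cap\cT^G$.
\begin{enumerate}
\item\label{toe_1} The $G$-algebra $\cT$ is free, $\cT$ is the Toeplitz--Pimsner algebra of $X$ over $P$, and $\cT^G$ is that of $Y$ over $P^G$.
\item\label{toe_2} Every positive $b\in P^G$ with $\varphi(b)>0$ is full in $\cT^G$.
\item\label{toe_3} If $P$ is unital, $P^G\neq\bC$, and $\varphi$ is faithful on $P^G$, then $\cT^G$ is properly infinite.
\end{enumerate}
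\end{lem}

\begin{proof}
\ref{toe_1} The inclusion $P\subset\cT$ is non-degenerate, so $\cT$ is free. In the Fock representation induced from a faithful representation of $P^\sim$, the algebra $P^\sim$ acts faithfully on the orthogonal complement of the range of $P^\sim s$. Hence \ref{T_FR} gives $C^*(P,X)\cong\cT_X$ and $C^*(P^G,Y)\cong\cT_Y$.

It remains to see that $\cT^G=C^*(P^G,Y)$. The entries of the vectors in the spaces $\cT_U\cap X^{n_U}$ span a dense subspace of $X$. By freeness, such a vector $a$ is a limit of finite sums of vectors $b(c^*a)$ with $b,c\in P_U$, and $c^*a\in Y$. Thus $X=\cspan PY$. The same argument applied to $X^*$ gives $X=\cspan YP$. It follows that $\cT=\cspan\bigcup_{k,l\geq0}Y^kP(Y^*)^l$. Applying $E$ proves the claim.

\ref{toe_2} For $y\in P^G$, the element $z:=b^{1/2}sy=b^{1/4}(b^{1/4}sy)$ lies in the ideal of $\cT^G$ generated by $b$, and $z^*z=\varphi(b)y^*y$. So this ideal contains $P^G$, and hence an approximate unit of $\cT^G$.

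\ref{toe_3} Take $x\in P^G$ with $\varphi(x)=0$ and $\varphi(x^*x)=1$. Then $s$ and $xs$ are isometries with orthogonal ranges.
\end{proof}

\subsection{A nuclear starting point}

\begin{df}\label{def_adm}
An \emph{admissible pair} $(Q,\beta)$ consists of a unital free $G$-algebra $Q$ such that $Q^G$ is acyclic and properly infinite, and a u.c.p.\ map $\beta\colon Q\to\cM$ such that $\pi\beta$ is an injective $*$-homomorphism.
\end{df}

The map $\beta$ is not subject to any equivariance condition. To find a first admissible pair, we replace $C^u(G)$ by a nuclear free $G$-algebra whose fixed point algebra is still $KK$-equivalent to $\bC$. This is a concrete version of the cellular approximation of Meyer--Nest \cite{MN}.

\begin{prop}\label{prop_start}
There is an admissible pair.
\end{prop}

\begin{proof}
Let $\bU$ be the direct sum of countably infinitely many copies of each irreducible representation of $G$, acting on a Hilbert space $\cH$. Fix a rank one projection $e\in\cK(\cH)$ onto an invariant vector. For a $G$-algebra $R$, let $R^s$ be $\cK(\cH)\otimes R$ with the action $z\mapsto\bU^*\delta(z)\bU$. The embedding $R\to R^s$, $x\mapsto e\otimes x$, is equivariant. The fixed point algebra $(R^s)^G$ is stable and is the closed union of the algebras $\End_U(R)$ over the finite dimensional subrepresentations $U$ of $\bU$. In particular, it contains $R^G$ as a full corner if $R$ is free. Moreover, $R^s$ is always free. Indeed, for each $U$ there is a unitary intertwiner $w$ from $\bU$ to $\bU\otimes U$. Viewing $w$ as a column of $n_U$ operators on $\cH$, we have $wb\in(R^s)_U$ for $b\in(R^s)^G$, and the elements $wbb^*w^*$ contain an approximate unit of $\bM_{n_U}(R^s)$.

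We construct free $G$-algebras $P_0\subset P_1\subset\cdots$ and compatible homomorphisms $\chi_n\colon K_0(P_n)\to\bZ$ such that $P_n^G$ is stable, both $P_n$ and $P_n^G$ are nuclear and satisfy the UCT, and the groups
\[
K_1(P_n^G)\qquad\text{and}\qquad N_n:=\Ker\bigl(K_0(P_n^G)\to K_0(P_n)\xrightarrow{\chi_n}\bZ\bigr)
\]
vanish in $K_*(P_{n+1}^G)$. Start with $P_0:=\bC^s$ and $\chi_0[e]:=1$. Note that $P_0^G$ is a $c_0$-sum of copies of $\cK$.

Suppose that $P_n$ is given. By the UCT, there are a countable $c_0$-sum $D$ of copies of $\bC$ and $C_0(\bR)$ and an extension of $D$ by $P_n^G$ whose boundary maps have images $K_1(P_n^G)$ and $N_n$. Pushing it out along the non-degenerate inclusion $P_n^G\subset P_n$, we get an extension
\[
0\to P_n\to R\to D\to0 .
\]
Each element of $R$ has the form $m+z$, with $m$ in the original extension and $z\in P_n$. The formula $\delta(m+z):=1\otimes m+\delta(z)$ makes $R$ a $G$-algebra, and $R^G$ is the original extension. Put $P_{n+1}:=R^s$. The two groups above vanish in $K_*(R^G)$ and hence in $K_*(P_{n+1}^G)$. The algebra $P_{n+1}^G$ is an extension of $(D^s)^G=P_0^G\otimes D$ by $(P_n^s)^G$, and the latter is Morita equivalent to $P_n^G$. So $P_{n+1}^G$ and $P_{n+1}$ are nuclear and satisfy the UCT. By naturality, $\chi_n$ vanishes on the image of the boundary map $K_1(D)\to K_0(P_n)$. It therefore descends to the image of $K_0(P_n)$ in $K_0(R)$. This image is a direct summand because $K_0(D)$ is free abelian. Hence $\chi_n$ extends to a homomorphism $\chi_{n+1}$ on $K_0(R)\cong K_0(P_{n+1})$.

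Let $P:=\varinjlim P_n$ and $\chi:=\varinjlim\chi_n$. Then $P$ is free, $P$ and $P^G$ are nuclear and satisfy the UCT, and
\[
\chi[e]=1,\qquad K_0(P^G)=\bZ[e]\cong\bZ,\qquad K_1(P^G)=0 .
\]
Take an invariant state $\varphi$ with $\varphi(e)>0$, and put $Q:=e\cT(P,\varphi)e\otimes\cO_\infty$ with the trivial action on $\cO_\infty$. By Lemma \ref{lem_toeplitz}, $e$ is full in $\cT(P,\varphi)^G$, and so also in $\cT(P,\varphi)$. By Remark \ref{rem_free} and \ref{T_KK}, $Q$ is free and nuclear, and $Q^G$ is acyclic and properly infinite. Moreover, the UCT lifts $\chi$ to an element of $KK(Q,\bC)$ sending $[1]$ to $[1]$. Composing it with $\bC\to\cQ$ and using Theorem \ref{thm_input}\ref{in_corona} and \ref{in_K}, we obtain a unital embedding $Q\to\cQ$. By the Choi--Effros theorem, it has a u.c.p.\ lift $\beta$.
\end{proof}

\section{Outer actions on the Jiang--Su algebra}\label{sec_main}

We will use the following dilation twice. Let $C$ be unital and separable, and let $\beta\colon C\to\cM=\cL(\cW)$ be u.c.p.\ with $\pi\beta$ multiplicative. The KSGNS construction gives a countably generated Hilbert $\cW$-module $\cE_0$, a unital $*$-homomorphism $\Pi\colon C\to\cL(\cE_0)$, and an isometry $V\in\cL(\cW,\cE_0)$ with $\beta=V^*\Pi(\cdot)V$. Put $p:=VV^*$. Since $|(1-p)\Pi(x)V|^2=-D_\beta(x^*,x)\in\cW$, we have
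\begin{equation}\label{eq_dilation}
[p,\Pi(x)]\in\cK(\cE_0),\qquad\|[p,\Pi(x)]\|^2=\max\{\|D_\beta(x^*,x)\|,\|D_\beta(x,x^*)\|\}.
\end{equation}

\subsection{Restoring a trace}

\begin{lem}\label{lem_cover}
To each admissible pair $(Q,\beta)$ one can associate a unital free $G$-algebra $P$, an equivariant $*$-homomorphism $r\colon P\to Q$, and an equivariant u.c.p.\ map $\iota\colon Q\to P$ with $r\iota=\id$, such that the following hold.
\begin{enumerate}
\item\label{cov_1} $P^G$ is acyclic and has a unique tracial state. An element $b\in P^G$ is full if $r(b)$ is full in $Q^G$.
\item\label{cov_2} There is a unital $*$-homomorphism $\rho\colon P\to\cM$ with $\rho^{-1}(\cW)=\Ker r$.
\item\label{cov_3} There is a point-norm continuous path $(\sigma_t)_{t\in[0,1]}$ of unital representations of $P$ on a separable Hilbert space $\cH$ such that $\sigma_0(\Ker r)=0$ and $\sigma_1$ is faithful. For some unit vector $\xi\in\cH$, the state $\varphi:=\langle\xi,\sigma_1(\cdot)\xi\rangle$ is invariant and is faithful on $P^G$.
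\item\label{cov_4} Let $(Q,\beta_m)$ be admissible pairs such that $(\beta_m)_m$ is asymptotically multiplicative on a $G$-subalgebra $C\subset Q$. Then the associated maps $\iota_m$ are asymptotically multiplicative on $C$.
\end{enumerate}
\end{lem}

\begin{proof}
Dilate $\beta$ as above. Put $\cE:=\cE_0\oplus(\ell^2\otimes\cW)$, and extend $\Pi$ to $\cE$ by a unital representation of $Q$ on $\ell^2$. Then $\Pi$ is injective because $\beta$ is. We have $\cK(p\cE)\cong\cW$, and Kasparov's stabilization theorem gives $\cK(\cE)\cong\cK((1-p)\cE)\cong\cW\otimes\cK$. Define
\begin{align*}
I&:=\{f\in C([0,1],\cK(\cE))\mid f(0)=0,\ [p,f(1)]=0\},\\
\Lambda(x)(t)&:=(1-t)\Pi(x)+t\bigl(p\Pi(x)p+(1-p)\Pi(x)(1-p)\bigr)\qquad(x\in Q).
\end{align*}
The map $\Lambda\colon Q\to C([0,1],\cL(\cE))$ is u.c.p., its values multiply $I$, and $D_\Lambda$ takes values in $I$ by \eqref{eq_dilation}. Hence $R:=\Lambda(Q)+I$ is a C*-algebra, and $r_0:=\Pi^{-1}\ev_0\colon R\to Q$ is a $*$-homomorphism with kernel $I$ and section $\Lambda$. Put
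\[
\iota:=(\id\otimes\Lambda)\delta,\qquad P:=\iota(Q)+C^u(G)\otimes I\subset C^u(G)\otimes R,\qquad r:=(\epsilon_G\otimes r_0)|_P .
\]
Then $D_\iota$ takes values in $C^u(G)\otimes I$ and $r\iota=\id$. So $P$ is a C*-algebra and $\Ker r=C^u(G)\otimes I$. Since $(\Delta\otimes\id)\iota=(\id\otimes\iota)\delta$, the map $\Delta\otimes\id$ makes $P$ a $G$-algebra for which $r$ and $\iota$ are equivariant. It is free by Remark \ref{rem_free}.

\ref{cov_1} We have $P^G=1\otimes(\Lambda(Q^G)+I)$ and exact sequences
\[
0\to I\to P^G\to Q^G\to0,\qquad 0\to C_0((0,1),\cW\otimes\cK)\to I\to\cW\oplus(\cW\otimes\cK)\to0 .
\]
Thus $I$ is nuclear and $KK$-equivalent to $0$, and so $P^G$ is acyclic. Stable C*-algebras have no tracial state, so $I$ has exactly one. Every bounded trace on $P^G$ is the sum of the canonical extension of its restriction to $I$ and a trace that factors through $Q^G$. The second summand vanishes because $Q^G$ is properly infinite. Hence $P^G$ has a unique tracial state. If $r(b)$ is full, then the quotient of $P^G$ by the ideal generated by $b$ is a unital quotient of $I$. It is zero, since the primitive quotients $\cW$ and $\cW\otimes\cK$ of $I$ are non-unital.

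\ref{cov_2} The values of $\ev_1$ on $R$ commute with $p$, so $\rho:=\epsilon_G\otimes V^*\ev_1(\cdot)V$ is a unital $*$-homomorphism. It satisfies $\pi\rho=\pi\beta r$, and $\pi\beta$ is injective.

\ref{cov_3} Take a faithful unital representation $\varrho$ of $\Pi(Q)+\cK(\cE)$ of infinite multiplicity and a faithful unital representation $\varrho_G$ of $C^u(G)$ containing the GNS representation of $h$, both on separable Hilbert spaces. Put
\[
\varrho_t:=\bigoplus_{\lambda\in\bQ\cap[0,1]}\varrho\circ\ev_{\lambda t},\qquad\sigma_t:=(\varrho_G\otimes\varrho_t)|_P .
\]
This path is point-norm continuous, and $\varrho_0(I)=0$. The representation $\varrho_1$ of $R$ is faithful and has infinite multiplicity, so it has a faithful vector state $\psi$. Take $\varphi:=(h\otimes\psi)|_P$.

\ref{cov_4} For $x\in C$, we have $\|\Lambda_m(x)-\Pi_m(x)\|=\|[p_m,\Pi_m(x)]\|\to0$ by \eqref{eq_dilation}. Approximating $\delta(x)\in C^u(G)\otimes C$ by sums of elementary tensors, we get $\|\iota_m(x)-(\id\otimes\Pi_m)\delta(x)\|\to0$. The maps $(\id\otimes\Pi_m)\delta$ are multiplicative.
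\end{proof}

\subsection{Approximate lifts}

The map $\pi\rho$ in Lemma \ref{lem_cover} sees only the quotient $Q$. The next lemma makes it faithful, at the cost of an arbitrarily small loss of multiplicativity of $\rho$. Step 2 of the proof adapts Voiculescu's argument for the homotopy invariance of quasidiagonality \cite{Voi}.

\begin{lem}\label{lem_lift}
Let $C$ be a unital separable C*-algebra, $\rho\colon C\to\cM$ be a unital $*$-homomorphism, and $J:=\rho^{-1}(\cW)$. Suppose that $C/J$ is properly infinite, and that there is a point-norm continuous path $(\sigma_t)_{t\in[0,1]}$ of unital representations of $C$ on a separable Hilbert space $\cH$ such that $\sigma_0(J)=0$ and $\sigma_1$ is faithful. Then, for each finite $F\subset C$ and $\eps>0$, there is an $(F,\eps)$-multiplicative u.c.p.\ map $\beta\colon C\to\cM$ such that $\pi\beta$ is an injective $*$-homomorphism.
\end{lem}

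\begin{proof}
Put $L:=C_0((0,1],\cK(\cH))$ and regard $\cB(\cH)\subset\cM(L)$ as constant functions. Let $\cW_\cU\subset\cM_\cU$ be the norm ultrapowers.

\step{1} We construct an injective $*$-homomorphism $\kappa\colon L\to\cW_\cU$ such that
\begin{equation}\label{eq_kappa}
\rho(x)\kappa(k)=\kappa(\sigma_0(x)k),\qquad w\kappa(k)=0\qquad(x\in C,\ k\in L,\ w\in\cW).
\end{equation}
Take isometries $v_1,v_2,\ldots\in\sigma_0(C)$ with orthogonal ranges and a dense sequence $(\xi_i)$ in the unit sphere of $\cH$. The unit vector $\Omega:=\sum_i2^{-i/2}v_i\xi_i$ is cyclic for $\sigma_0$. Its vector state vanishes on $J$, so it has the form $\omega\rho$ for a state $\omega$ on $\cM$ that vanishes on $\cW$. Apply Lemma \ref{lem_excise} to $\omega$ and $\rho(C)\cup\cW$, and put $a:=(a_m)_m\in\cW_\cU$. Then
\[
a\rho(x)a=\langle\Omega,\sigma_0(x)\Omega\rangle a^2,\qquad\cW a=0 .
\]
Since $\cW$ is projectionless, each $a_m$ has spectrum $[0,1]$, and so does $a$. Identify $C_0((0,1])$ with $C^*(a)$. The assignment $\sigma_0(x)\Omega\otimes f\mapsto\rho(x)f(a)$ preserves inner products, and thus embeds the Hilbert module $\cH\otimes C_0((0,1])$ into $\cW_\cU$. The induced embedding $\kappa$ of its algebra $L$ of compact operators satisfies \eqref{eq_kappa}.

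\step{2} Let $F\subset C$ be finite and $\eps>0$. We find a completely positive contraction $\psi\colon C\to L$ and a contraction $k\in L$ such that, with $g:=\psi(1)$, the map
\[
\Psi(x):=(1-g)^{1/2}\sigma_0(x)(1-g)^{1/2}+\psi(x)\in\sigma_0(x)+L
\]
satisfies $\|D_\Psi(x,y)\|<\eps$ and $\|\Psi(x)k\|>\|x\|-\eps$ for all $x,y\in F$.

Let $f_0,\ldots,f_N$ be the piecewise linear partition of unity on $[0,1]$ with nodes $i/N$ and $f_i(i/N)=1$. Put $\Sigma(x)(t):=\sum_if_i(t)\sigma_{i/N}(x)$. As $N\to\infty$, this function converges uniformly to $t\mapsto\sigma_t(x)$. So we can fix $N$ such that $\Sigma$ is $(F,\eps/2)$-multiplicative. Let $D\subset\cB(\cH)$ be the C*-algebra generated by the $\sigma_{i/N}(C)$, and let $(e_m)$ be an approximate unit of $L$ that is quasicentral for $D$. Define
\[
\Psi_m(x):=\sum_{i=0}^Nf_i(e_m)^{1/2}\sigma_{i/N}(x)f_i(e_m)^{1/2}.
\]
This map has the required form, with $\psi$ the sum of the terms with $i\geq1$. In the sequence algebra of $\cM(L)$, the element $(e_m)_m$ commutes with $D$. This gives a $*$-homomorphism on $C([0,1],D)$ that sends $\Sigma(x)$ to $(\Psi_m(x))_m$. Hence $\limsup_m\|D_{\Psi_m}(x,y)\|\leq\eps/2$ for $x,y\in F$. Also, $\Psi_m(x)\to\sigma_1(x)$ strictly. Choose a contraction $k$ with $\|\sigma_1(x)k\|>\|x\|-\eps$ for $x\in F$, and take $\Psi:=\Psi_m$ for large $m$.

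\step{3} Let $\beta\colon C\to\cM$ be u.c.p.\ with $\pi\beta=\pi\rho$, let $F\subset C$ and $K\subset\cW$ be finite, and let $\eps>0$. We find a u.c.p.\ map $\beta'\colon C\to\cM$ with $\pi\beta'=\pi\rho$ and a contraction $d\in\cW$ such that, for $x,y\in F$ and $w\in K$,
\begin{equation}\label{eq_insert}
\begin{aligned}
\|D_{\beta'}(x,y)-D_\beta(x,y)\|&<\eps,&\qquad\|(\beta'(x)-\beta(x))w\|&<\eps,\\
\|\beta'(x)d\|&>\|x\|-\eps,&\|wd\|&<\eps .
\end{aligned}
\end{equation}
Take $\psi,g,k,\Psi$ from Step 2. By the Choi--Effros theorem, $\kappa$ lifts to a sequence of completely positive contractions $\kappa_m\colon L\to\cW$. The maps
\[
\beta_m(x):=(1-\kappa_m(g))^{1/2}\beta(x)(1-\kappa_m(g))^{1/2}+\kappa_m(\psi(x))
\]
are u.c.p.\ and satisfy $\pi\beta_m=\pi\rho$. Since $\beta-\rho$ takes values in $\cW$, \eqref{eq_kappa} remains true with $\beta$ in place of $\rho$. So the induced map $\beta_\cU\colon C\to\cM_\cU$ is given by $\beta_\cU(x)=\beta(x)+\kappa(\Psi(x)-\sigma_0(x))$. Using \eqref{eq_kappa} and its adjoint again, we obtain
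\[
D_{\beta_\cU}(x,y)=D_\beta(x,y)+\kappa(D_\Psi(x,y)),\qquad\beta_\cU(x)w=\beta(x)w,\qquad\beta_\cU(x)\kappa(k)=\kappa(\Psi(x)k).
\]
As $\kappa$ is isometric, $\beta':=\beta_m$ and $d:=\kappa_m(k)$ satisfy \eqref{eq_insert} for a suitable $m$.

\step{4} Now let $F$ and $\eps$ be as in the statement. Take an increasing sequence of finite self-adjoint sets $F_n\supset F$ with dense union in $C$, and a strictly positive element $e\in\cW$. Put $\eps_n:=2^{-n}\eps$ and $\beta^{(0)}:=\rho$. For $n\geq1$, let $(\beta^{(n)},d_n)$ be given by Step 3 applied to $\beta^{(n-1)}$, $F_n$, $\{e,d_1,\ldots,d_{n-1}\}$, and $\eps_n$.

By \eqref{eq_insert}, the maps $\beta^{(n)}$ converge pointwise in the strict topology to a u.c.p.\ map $\beta$. For $x,y\in\bigcup_nF_n$, the elements $D_{\beta^{(n)}}(x,y)\in\cW$ converge in norm, necessarily to $D_\beta(x,y)$. Thus $\pi\beta$ is multiplicative and $\beta$ is $(F,\eps)$-multiplicative. Moreover, $\|\beta(x)d_n\|\geq\|x\|-2\eps_n$ for $x\in F_n$, while $\|wd_n\|\to0$ for all $w\in\cW$. Therefore $\|\beta(x)+w\|\geq\|x\|$ for all $x\in C$ and $w\in\cW$, so $\pi\beta$ is injective.
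\end{proof}

\begin{prop}\label{prop_step}
Let $(Q,\beta)$ be an admissible pair, let $P$ and $\varphi$ be as in Lemma \ref{lem_cover}, and put $Q':=\cT(P,\varphi)$. For each finite $F\subset P$ and $\eps>0$, there is an $(F,\eps)$-multiplicative u.c.p.\ map $\beta'\colon Q'\to\cM$ such that $(Q',\beta')$ is admissible.
\end{prop}

\begin{proof}
By Lemma \ref{lem_toeplitz} and \ref{T_KK}, $Q'$ is free and its fixed point algebra is acyclic and properly infinite. We use the notation of Lemma \ref{lem_cover} and identify $P$ with $\sigma_1(P)$. Put
\[
L:=C_0((0,1],\cK(\cH)),\qquad C:=P+L\subset C([0,1],\cB(\cH)).
\]
Define $b\in L$ by $b(t):=te_\xi$, where $e_\xi$ is the projection onto $\bC\xi$. Then $bxb=\varphi(x)b^2$ for $x\in P$.

Lemma \ref{lem_lift} applies to $C$ and $\rho\circ\ev_0$. Indeed, the relevant quotient of $C$ is $Q$, and a suitable path is $t\mapsto\bigoplus_\lambda\sigma_t\circ\ev_0$ followed by $t\mapsto\bigoplus_\lambda\ev_{\lambda t}$, where $\lambda$ runs over $\bQ\cap[0,1]$. We obtain an $(F,\eps)$-multiplicative u.c.p.\ map $\beta_C\colon C\to\cM$ such that $\theta:=\pi\beta_C$ is an injective $*$-homomorphism. Since $\cQ$ is purely infinite and simple, there is $y\in\cM$ with $\pi(y)^*\theta(b)^2\pi(y)=1$.

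Let $(\cE_0,\Pi,V,p)$ be the dilation of $\beta_C$. Put $\cE:=\cE_0\oplus(\cH\otimes\ell^2\otimes\cW)$, and extend $\Pi$ by $\ev_1\otimes1\otimes1$ on the second summand. By the stabilization theorem, there is an isometry $W\in\cL(\cE)$ with range in $\xi\otimes\ell^2\otimes\cW$. It satisfies $pW=0$ and $W^*\Pi(x)W=\varphi(x)1$ for $x\in P$. We write $\equiv$ for equality modulo $\cK(\cE)$. By \eqref{eq_dilation}, the operator $T:=\Pi(b)VyV^*$ satisfies
\[
T\cE\subset\cE_0,\qquad T^*\Pi(x)T=\varphi(x)T^*T\quad(x\in P),\qquad T\equiv V\beta_C(b)yV^*,\qquad T^*T\equiv p .
\]
These properties persist if we replace $T$ by $Tf(T^*T)$, where $f(t):=\min\{1,t^{-1/2}\}$. So we may assume that $T$ is a contraction. Put
\[
S:=T+W(1-T^*T)^{1/2}.
\]
The ranges of $T$ and $W$ lie in orthogonal $\Pi$-invariant summands. Hence $S^*\Pi(x)S=\varphi(x)1$ for $x\in P$. Also, $S\equiv V\beta_C(b)yV^*+W(1-p)$, so $[p,S]\equiv0$. By universality, $\Pi|_P$ extends to a $*$-homomorphism $\Pi'\colon Q'\to\cL(\cE)$ with $\Pi'(s)=S$. The u.c.p.\ map $\beta':=V^*\Pi'(\cdot)V$ agrees with $\beta_C$ on $P$, and $\pi\beta'$ is a $*$-homomorphism with $\pi\beta'(s)=\theta(b)\pi(y)$.

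It remains to see that $\pi\beta'$ is injective. Since $\theta$ is injective, there is a representation of $\cQ$ on a Hilbert space $\cG$ whose composition with $\theta$ contains $\ev_0\colon C\to\cB(\cH)$ as a subrepresentation. The algebra $P$ acts faithfully on this copy of $\cH$, which is orthogonal to $\theta(L)\cG$ and hence to $\pi\beta'(PsP)\cG$. Now \ref{T_FR} applies.
\end{proof}

\subsection{The limit}

\begin{thm}\label{thm_main}
Let $G$ be a compact quantum group with $\Irr G$ countable. There is an outer $\Rep G$-action $\alpha$ on $\cZ$ such that $\alpha(U)\cong\cZ^{n_U}$ as a right Hilbert module for every $U$. Moreover, $\Rep G$ acts outerly on every C*-algebra $D$ with $D'\cap\cM(D)=\bC$ and $\cZ\otimes D\cong D$.
\end{thm}

\begin{proof}
We form a generalized inductive limit in the sense of \cite{BK}.

\step{1} Let $(Q_0,\beta_0)$ be given by Proposition \ref{prop_start}. Given an admissible pair $(Q_n,\beta_n)$, take $P_n,r_n,\iota_n,\rho_n,\varphi_n$ from Lemma \ref{lem_cover}, and put $B_n:=P_n^G$. Let $Q_{n+1}:=\cT(P_n,\varphi_n)$, with generating isometry $s_n$, and choose $\beta_{n+1}$ by Proposition \ref{prop_step}. The equivariant u.c.p.\ maps
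\[
j_n:=\iota_{n+1}|_{P_n}\colon P_n\to P_{n+1}
\]
are complete isometries, because $r_{n+1}j_n$ is the inclusion $P_n\subset Q_{n+1}$. Write $j_{n,m}\colon P_n\to P_m$ for their compositions and $j_{n,\infty}\colon P_n\to\prod_mP_m/\bigoplus_mP_m$ for the induced unital complete isometry.

Once $P_n$ is constructed, we choose a finite set $F_n\subset P_n$ and $0<\eps_n\leq2^{-n}$. By Proposition \ref{prop_step} and Lemma \ref{lem_cover}\ref{cov_4}, we can then choose $\beta_{n+1}$ so that $j_n$ is $(j_{k,n}(F_k),2^{-n-1}\eps_k)$-multiplicative for all $k\leq n$. Summing the errors, we get:
\begin{equation}\label{eq_mult}
j_{n,\infty}\text{ is $(F_n,\eps_n)$-multiplicative for every $n$.}
\end{equation}
Below we impose several conditions on $(F_n,\eps_n)$. Each of them asks that $F_n$ be large and $\eps_n$ be small, in terms of the construction up to $P_n$ only. They can therefore be met simultaneously.

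For bookkeeping, fix dense sequences in $P_k$, in the set of positive norm one elements of $B_k$, and in $B_k\otimes\cO_\infty$. Let $X_n\subset P_n$, $Y_n\subset B_n$, and $Z_n\subset B_n\otimes\cO_\infty$ consist of the images of the first $n$ terms of the respective sequences for all $k\leq n$.

\step{2} Let $P$ be the closure of $\bigcup_nj_{n,\infty}(P_n)$. We require $X_n\subset F_n$. Then \eqref{eq_mult} gives
\begin{equation}\label{eq_product}
j_{n,\infty}(x)j_{n,\infty}(y)=\lim_{m\to\infty}j_{m,\infty}\bigl(j_{n,m}(x)j_{n,m}(y)\bigr)\qquad(x,y\in P_n),
\end{equation}
so $P$ is a unital C*-algebra. The formula $\delta(j_{n,\infty}(x)):=(\id\otimes j_{n,\infty})\delta(x)$ defines a $*$-preserving contraction $P\to C^u(G)\otimes P$. It is multiplicative, since \eqref{eq_product} extends to $C^u(G)\otimes P_n$ by approximation with elementary tensors. Thus $P$ is a $G$-algebra and the maps $j_{n,\infty}$ are equivariant. Applying $E$, we see that $A:=P^G$ is the closure of $\bigcup_nj_{n,\infty}(B_n)$.

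Enumerate $\Irr G$. For each $U$ among its first $n$ members, write $1=\sum_ia_ib_i^*$ with finitely many $a_i,b_i\in(P_n)_U$. We choose $(F_n,\eps_n)$ so that \eqref{eq_mult} forces $\sum_ij_{n,\infty}(a_i)j_{n,\infty}(b_i)^*$ to be invertible. Then $P$ is free.

\step{3} We show that $A$ is nuclear and simple and has a unique tracial state. The identity of $B_n$ approximately factors through matrix algebras by u.c.p.\ maps. By Arveson's theorem, a u.c.p.\ map $B_n\to\bM_k$ extends along $j_{n,\infty}$ to $A$. Hence $A$ is nuclear.

For $y\in Y_{n-1}$, put $y':=j_{n-1}(y)\in B_n$. Then $r_n((y'-\frac12)_+)=(y-\frac12)_+$ is a non-zero positive element of $B_{n-1}$. By Lemmas \ref{lem_toeplitz}\ref{toe_2} and \ref{lem_cover}\ref{cov_1}, $(y'-\frac12)_+$ is full in $B_n$. Thus $\sum_ic_i^*(y'-\frac12)_+c_i=1$ for finitely many $c_i\in B_n$. Using polynomial approximation, we choose $(F_n,\eps_n)$ so that \eqref{eq_mult} forces
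\[
\sum_ij_{n,\infty}(c_i)^*\bigl(j_{n,\infty}(y')-\tfrac12\bigr)_+j_{n,\infty}(c_i)
\]
to be invertible. A positive norm one element $a\in A$ is at distance less than $\frac12$ from some such $j_{n,\infty}(y')$. The ideal generated by $a$ then contains $(j_{n,\infty}(y')-\frac12)_+$, so it is $A$. Thus $A$ is simple.

The formula $\tau((x_m)_m):=\lim_\cU\tau_\cW(\rho_m(x_m))$ defines a tracial state on $P$, and hence on $A$. Let $\tau_n$ be the unique tracial state on $B_n$. By the Hahn--Banach theorem, $y-\tau_n(y)1$ lies in the closed span of the commutators in $B_n$ for each $y\in B_n$. We choose $(F_n,\eps_n)$ so that, for $y\in Y_n$, the element $j_{n,\infty}(y)-\tau_n(y)1$ is within $2^{-n}$ of a sum of commutators in $A$. Any two tracial states on $A$ then differ by at most $2^{1-n}$ on $j_{n,\infty}(Y_n)$. These sets increase and have dense linear span, so the tracial state on $A$ is unique.

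\step{4} We show that $A$ is acyclic. Apply Lemma \ref{lem_local} to $B_n\otimes\cO_\infty$, $Z_n$, and $2^{-n}$. We choose $(F_n,\eps_n)$ so that the isometric u.c.p.\ map $j_{n,\infty}\otimes\id\colon B_n\otimes\cO_\infty\to A\otimes\cO_\infty$ is as multiplicative as the lemma demands. By Step 3, its target is purely infinite and simple. Consequently, every finite subset of $A\otimes\cO_\infty$ is approximately contained in a unital copy of $\cO_\infty$. So $A\otimes\cO_\infty$ satisfies the UCT by Theorem \ref{thm_input}\ref{in_D}, its $K_1$-group vanishes, and its $K_0$-group is generated by $[1]$. The same holds for $A$, since $A\to A\otimes\cO_\infty$ is a $KK$-equivalence. The class $[1]\in K_0(A)$ has infinite order because $A$ has a tracial state. Hence $A$ is acyclic.

\step{5} We show that $A'\cap P=\bC$. Put $t_n:=\iota_{n+1}(s_n)\in B_{n+1}$, and require $t_n\in F_{n+1}$. Let $a\in A'\cap P$ and $\eta>0$. For all large $n$, there is $x\in X_n$ with $\|j_{n,\infty}(x)-a\|<\eta$. Both $j_n(x)$ and $t_n$ lie in $F_{n+1}$, and $j_{n+1,\infty}$ is isometric. So \eqref{eq_mult} gives $\|[j_n(x),t_n]\|\leq2\eta+2\eps_{n+1}$. Applying $r_{n+1}$ and using \eqref{eq_toeplitz}, we get
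\[
\|\varphi_n(x)1-x\|=\|s_n^*(xs_n-s_nx)\|\leq2\eta+2\eps_{n+1}.
\]
Thus $a$ is within $3\eta+2\eps_{n+1}$ of $\bC1$, and so $a\in\bC1$.

\step{6} By Theorem \ref{thm_input}\ref{in_Z}, $A\otimes\cZ\cong\cZ$. For $D$ as in the statement, it follows that $A\otimes D\cong A\otimes\cZ\otimes D\cong D$. So Lemma \ref{lem_functor} gives an outer action on $D$, and in particular the outer action $\alpha(U):=P_U\otimes\cZ$ on $\cZ$.

By freeness, there is an $n_U\times m$ matrix $v$ with columns in $P_U$ and $vv^*=1$. Then $e:=v^*v\in\bM_m(A)$ is a projection and $P_U\cong eA^m$. Since $\tau$ is tracial on all of $P$, the unnormalized trace of $e$ is $n_U$. Projections over $\cZ$ are classified by their traces \cite{JS}, so $\alpha(U)\cong\cZ^{n_U}$.
\end{proof}

\section{Variants and applications}\label{sec_app}

\subsection{Actions of discrete quantum groups}

Let $\Gamma$ be the dual of $G$. A left $\Gamma$-action on a unital C*-algebra $B$ amounts to unital $*$-homomorphisms $\gamma_U\colon B\to\bM_{n_U}(B)$, natural in $U\in\Rep G$, such that $\gamma_{\mathbf 1}=\id$ and $(\id\otimes\gamma_{U'})\gamma_U=\gamma_{U\otimes U'}$. It preserves a trace $\tau$ if $(\id\otimes\tau)\gamma_U=\tau(\cdot)1$. It is outer if the associated $\Rep G$-action is outer (see \cite[Appendix A]{Kit2}). When $B$ has trivial center, Frobenius reciprocity shows that this is the case if and only if, for every non-trivial irreducible $U$, there is no non-zero $\zeta\in B^{n_U}$ with $\gamma_U(x)\zeta=\zeta x$ for all $x\in B$.

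\begin{thm}\label{thm_genuine}
Suppose that $\Irr G$ is countable and that $\cO(G)$ embeds unitally into $\cM(N)$, where $N$ is a separable nuclear C*-algebra with a faithful tracial state. Then $\Gamma$ has a trace-preserving outer left action on $\cZ$ whose normal extension to $\cR$ is outer.
\end{thm}

This implies Theorem \ref{main_B}(1). Indeed, $\Gamma$ is RFD when the finite dimensional $*$-representations separate the points of $\cO(G)$. Countably many of them then suffice, and we take for $N$ a $c_0$-sum of matrix algebras. If $\Gamma$ is amenable and of Kac type, we take $N=C^u(G)$, which is nuclear \cite{BMT} and has the faithful trace $h$.

Under this hypothesis, exact lifts are available and the cone is not needed. On the von Neumann algebra level, we obtain an infinite tensor product action of the kind used in \cite{Vaes} and \cite[Theorem 5.1]{Kit2}.

\begin{proof}
We proceed in three steps.

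\step{1} Let $\mu$ be a state on $C^u(G)$ that is faithful on $\cO(G)$, and let $U$ be a non-trivial irreducible representation. We claim that the matrix $\mu(U):=(\mu(u_{ij}))$ satisfies
\begin{equation}\label{eq_gap}
\|\mu(U)\|<1 .
\end{equation}
For $\eta\in\bC^{n_U}$, the vector $z:=U\eta-\mu(U)\eta$ satisfies $\mu(z^*z)=\|\eta\|^2-\|\mu(U)\eta\|^2$. If this vanishes, then $U\eta=\mu(U)\eta$, and applying $\epsilon_G$ gives $U\eta=\eta$. Hence $\eta=0$, as claimed.

Apply \eqref{eq_gap} to the trace $\mu$ coming from $\cM(N)$. It follows that the convolution powers of $\mu$ converge to $h$. In particular, $G$ is of Kac type. Put $N_1:=\bigoplus_{k\geq1}N^{\otimes k}$. The tensor powers of the given embedding define a $*$-homomorphism $C^u(G)\to\cM(N_1)$ that is injective on $\cO(G)$ and through which $h$ factors.

By Schafhauser \cite[Theorem A]{Sch}, a separable exact C*-algebra that satisfies the UCT and has a faithful amenable tracial state embeds into a simple unital AF-algebra with a unique tracial state. This applies to the nuclear $KK$-contractible algebra $N_1\otimes\cW$. The hereditary subalgebra $D$ generated by its image is simple and monotracial. So $\cM(N_1)\subset\cM(D)\subset\cM(D\otimes\cW)\cong\cM$ by Theorem \ref{thm_input}\ref{in_W}. We have obtained a unital $*$-homomorphism $\Theta\colon C^u(G)\to\cM$ that is injective on $\cO(G)$ and through which $h$ factors.

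\step{2} Put $\cW_0:=\cW$ and $\cW_{n+1}:=\cW\otimes\cW\otimes\cW_n$. All these algebras are isomorphic to $\cW$. We write $\tau$ for their traces and $\pi$ for the quotient maps onto their corona algebras. We construct unital free $G$-subalgebras
\[
C^u(G)\otimes\cW_n\subset P_n\subset C^u(G)\otimes\cM(\cW_n)
\]
for the action $\Delta\otimes\id$, such that $P_n^G=1\otimes B_n$ with $B_n$ acyclic. Start with $P_0:=C^u(G)\otimes\cW^\sim$.

Given $P_n$, the invariant state $\varphi:=h\otimes\tau$ is faithful on $B_n$ and factors through $\Theta\otimes\id\colon P_n\to\cM(\cW\otimes\cW_n)$. By Lemma \ref{lem_excise}, there are positive norm one elements $a_m\in\cW\otimes\cW_n$ with $\|a_m((\Theta\otimes\id)(x)-\varphi(x))a_m\|\to0$ for $x\in P_n$. Let $e\in\cW$ be strictly positive of norm one. Put $w_m:=f_m(e)$, where $f_m$ is a positive norm one continuous function supported in $(\frac1{m+1},\frac1m)$. Define a $*$-homomorphism $\beta\colon P_n\to\cM(\cW_{n+1})$ and two non-zero positive elements of the corona algebra by
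\[
\beta(x):=1\otimes(\Theta\otimes\id)(x),\qquad b:=\pi\Bigl(\sum_mw_{2m}\otimes a_{2m}\Bigr),\qquad c:=\pi\Bigl(\sum_mw_{2m+1}\otimes a_{2m+1}\Bigr),
\]
where the sums converge strictly. Since the $w_m$ are mutually orthogonal, for $x\in P_n$ we have
\[
b\,\pi\beta(x)\,b=\varphi(x)b^2,\qquad c\,\pi\beta(x)\,c=\varphi(x)c^2,\qquad c\,\pi\beta(x)\,b=0 .
\]
Choose $y$ in the corona algebra with $y^*b^2y=1$. Then $\pi\beta$ extends to a $*$-homomorphism $\theta$ on $\cT:=\cT(P_n,\varphi)$ with $\theta(s)=by$. Represent the corona algebra faithfully on $\cG$. The subspace $\cspan\theta(P_n)c\cG$ is orthogonal to $\theta(P_nsP_n)\cG$, and $B_n$ acts faithfully on it. So $\theta$ is injective on $\cT^G$ by Lemma \ref{lem_toeplitz}\ref{toe_1} and \ref{T_FR}.

Let $\tilde s\in\cM(\cW_{n+1})$ be a lift of $\theta(s)$, and consider the equivariant unital $*$-homomorphism $j_n:=(\id\otimes\beta)\delta$. Let $P_{n+1}$ be generated by $j_n(P_n)$, $1\otimes\tilde s$, and $C^u(G)\otimes\cW_{n+1}$. It is free by Remark \ref{rem_free}. Comparing generators, we have $(\id\otimes\pi)(P_{n+1})=(\id\otimes\theta)\delta(\cT)$. Applying $h\otimes\id$ gives $\pi(B_{n+1})=\theta(\cT^G)$, and thus an exact sequence
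\[
0\to\cW_{n+1}\to B_{n+1}\to\cT^G\to0 .
\]
The map $j_n$ restricts to the inclusion $B_n\to B_{n+1}$, $x\mapsto1\otimes1\otimes x$. By Lemma \ref{lem_toeplitz} and the proof of Lemma \ref{lem_cover}\ref{cov_1}, $B_{n+1}$ is acyclic and has a unique tracial state, and every non-zero positive element of $B_n$ is full in $B_{n+1}$. Hence $B:=\varinjlim B_n$ is acyclic and simple and has a unique tracial state. Therefore $B\otimes\cZ\cong\cZ$.

\step{3} For $k\geq1$, let $\Theta_k$ be the copy of $1\otimes\Theta$ on the factor $\cW\otimes\cW$ that is added in $\cW_k$. For $U\in\Rep G$, put $R_n:=\Theta_n(U)\cdots\Theta_1(U)$. The image of $U\in\bM_{n_U}(P_0)$ in $\bM_{n_U}(P_n)$ is $UR_n$. For $x\in B_n$, we therefore have
\[
\gamma_U(x):=R_n^*xR_n=(UR_n)^*x(UR_n)\in\bM_{n_U}(B_n).
\]
These maps are compatible with the inclusions $B_n\subset B_{n+1}$ and define a left $\Gamma$-action $\gamma$ on $B$. The matrix $R_n$ is the image of $U$ under a unital $*$-homomorphism. Since $G$ is of Kac type, its transpose is unitary, which shows that $\gamma$ preserves $\tau$. So $\gamma$ extends normally to the tracial completion $M$ of $B$.

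As $\cW_n\subset B_n\subset\cM(\cW_n)$, the factor $M$ is the infinite tensor product of the completions of the tensor factors. Let $M_n\subset M$ be the completion of $\cW_n$, with trace-preserving conditional expectation $E_n$. Suppose that $U$ is non-trivial and irreducible, and that $\zeta\in M^{n_U}$ satisfies $\gamma_U(x)\zeta=\zeta x$ for all $x\in M$. Then $\zeta_n:=R_n\zeta$ has entries in $M_n'\cap M$. For $k\leq n$, with $\mu:=\tau\Theta$, we get
\[
E_k(\zeta)=E_k(R_n^*\zeta_n)=R_k^*\,(\mu(U)^*)^{n-k}\,\tau(\zeta_n).
\]
By \eqref{eq_gap}, the right hand side tends to $0$ as $n\to\infty$. Thus $E_k(\zeta)=0$ for all $k$, and $\zeta=0$. By slicing, $\gamma\otimes\id$ is outer on $M\mathbin{\bar\otimes}\cR$, and hence also on $B\otimes\cZ\cong\cZ$.
\end{proof}

\subsection{Inclusions of arbitrary index}

\begin{cor}\label{cor_index}
For every real number $d\geq4$, there is a unital inclusion $\cZ\subset\bM_2(\cZ)$ with trivial relative commutant and a conditional expectation of Watatani index $d$, whose standard invariant is Temperley--Lieb--Jones.
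\end{cor}

\begin{proof}
Choose $q\in(0,1]$ with $(q+q^{-1})^2=d$. Let $U$ be the fundamental representation of $\SU_q(2)$, which has $n_U=2$ and intrinsic dimension $q+q^{-1}$. For $\alpha$ as in Theorem \ref{thm_main}, consider the left action $\cZ\to\cL(\alpha(U))\cong\bM_2(\cZ)$. This inclusion is the realization of the Q-system $\alpha(U\otimes\overline U)$, and a standard solution of the conjugate equations for $U$ gives a conditional expectation of index $(q+q^{-1})^2$ (see \cite{KPW,CHJP}). Since $\alpha$ is fully faithful, the higher relative commutants are the endomorphism algebras of the alternating tensor products of $U$ and $\overline U$. These are the Temperley--Lieb--Jones algebras, and the first of them is $\bC$.
\end{proof}

\begin{rem}\label{rem_weak}
Let $q\in(0,1]$ and let $\alpha$ be any action of $\Rep\SU_q(2)$ on $\cZ$. For the fundamental representation $U$, the right module $\alpha(U)$ is finitely generated and projective, hence free of some rank $k$. By the uniqueness of the trace, $\alpha$ extends to an action on $\cR$. The completion of $\alpha(U)$ is self-conjugate, so its left and right dimensions are both $k$. If it is irreducible, then its intrinsic dimension equals both $k$ and $q+q^{-1}$. Therefore, when $q+q^{-1}\notin\bZ$, no action of $\Rep\SU_q(2)$ on $\cZ$ stays outer on $\cR$. In this sense, Theorem \ref{main_A} cannot be strengthened to include outerness on the von Neumann completion.
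\end{rem}

\end{document}
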